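\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cp}{\rho_{\rm cp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\title{Phonon bounds and compressibility for quantum hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:}
We prove upper bounds, uniform in the volume, for the excitation spectrum and the bulk modulus of quantum hard spheres at zero temperature. For the dilute Bose gas in three dimensions, the lowest excitation energy at any momentum is at most Bogoliubov's value, up to a factor which tends to one with vanishing density. A bound which is linear at small momenta holds at every density below close packing. For both bosons and fermions, the ground state pressure is a locally Lipschitz function of the density up to close packing, so that there is no incompressible phase.

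\section{Introduction}

We study $N$ identical quantum hard spheres of diameter one in dimension $d\ge2$. They are described by the operator
\begin{equation}\label{ham}
H=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j)
\end{equation}
on the set where all $|x_i-x_j|>1$, with the Dirichlet condition at contact. Here $v$ is a decaying $C^2$ potential of either sign. The main example is $v=0$.

For bosons on a torus of side $L$, let $\omega(k)$ be the lowest energy at total momentum $k$ minus the ground state energy. Landau's theory predicts that $\omega(k)$ is linear in $|k|$ for small $k$. For $d=3$, $v=0$ and small density $\rho=N/L^3$, the theory of Bogoliubov \cite{Bog} and of Lee, Huang and Yang \cite{LHY} predicts elementary excitations of energy $\sqrt{|k|^4+16\pi\rho|k|^2}$. To justify these predictions in the thermodynamic limit is a long-standing problem, see Cornean, Derezi\'nski and Zi\'n \cite{CDZ}. We prove the corresponding upper bounds. We do not prove lower bounds for $\omega(k)$.

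Our first result is Theorem \ref{bogthm}. For $d=3$, $v=0$ and every $\varepsilon>0$ there is $\rho_\varepsilon>0$ such that
\begin{equation}\label{intro1}
\omega(k)\le(1+\varepsilon)\sqrt{|k|^4+16\pi\rho|k|^2}
\end{equation}
for all $N,L$ with $\rho\le\rho_\varepsilon$ and all $k\in\frac{2\pi}L\Z^3\setminus\{0\}$. In particular the spectral gap is at most $(1+2\varepsilon)\sqrt{16\pi\rho}\cdot2\pi/L$ for large $L$. The static density response is bounded from below by its Bogoliubov value with the same uniformity.

Bogoliubov's spectrum has been derived, with two-sided estimates, in mean-field limits by Seiringer \cite{Sei} and Derezi\'nski and Napi\'orkowski \cite{DN}, in the Gross--Pitaevskii limit by Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS}, and beyond that limit in \cite{BCS}. In these works the size of the box is limited in terms of the density. For hard spheres in the thermodynamic limit, the leading term of the ground state energy is due to Dyson \cite{Dy} and Lieb and Yngvason \cite{LY}, and the second term to Fournais and Solovej \cite{FS} and Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS}. Condensation and the momentum distribution are treated in the recent preprints \cite{OA}. These results concern bulk quantities, whereas the energy difference in (\ref{intro1}) can be as small as $1/L$.

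Our second result is Theorem \ref{linthm}, which needs no diluteness. It gives
\begin{equation}\label{intro2}
\omega(k)\le C(|k|+|k|^2),
\end{equation}
where $C$ depends only on $d$, $v$ and an upper bound for the chemical potential. It applies to all grand canonical ground states, and to suitable particle numbers at every limiting density below the close packing density $\cp$.

For smooth potentials a bound of the form (\ref{intro2}) follows from the third moment sum rule, see Puff \cite{Pu} and \cite[Theorem 5.2]{CDZ}. That sum rule contains second derivatives of the potential and gives no information for hard cores.

Our third result concerns the ground state energy density $e(\rho)$ and the pressure $P=\rho e'-e$. Convexity allows $e$ to have corners, as it does in a Mott insulator. Theorem \ref{pressthm} excludes them for both bosons and fermions: for each $\rho_1<\cp$,
\begin{equation}\label{intro3}
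0\le P(\rho')-P(\rho)\le C(\rho'-\rho),\qquad 0<\rho<\rho'<\rho_1 .
\end{equation}
For bosons with $d=3$ and $v=0$, Theorem \ref{soundthm} gives $e''(\rho)\le8\pi+o(1)$ as $\rho\to0$, and the constant $8\pi$ is optimal.

At positive temperature, continuity of the pressure is a classical topic, see Ruelle \cite{Ru}. For quantum hard cores Ginibre \cite{Gi} proved it for Boltzmann statistics and for bosons at low density. Pastur \cite{Pa} states a Lipschitz bound for the canonical pressure, for all statistics and a class of potentials which are $C^2$ outside a possible hard core. (We know \cite{Pa} only from its abstract, which asserts no uniformity in the temperature.) Continuity at each positive temperature does not decide the question at zero temperature: quantum lattice gases have the former property \cite{GR} and can still be Mott insulators \cite{ALSSY}.

We obtain all three results by deforming the exact ground state. A long-wave displacement of the particles does not preserve the hard core. We therefore modify it so that each cluster of nearly touching spheres moves rigidly, and we show that large clusters are exponentially rare. At low density a further two-body correction produces the sharp constant.

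Several ingredients are known. Comparing eigenvalues by transporting the quadratic form along a diffeomorphism glued from local translations is a technique of Burenkov and Davies \cite{BD} and Burenkov and Lamberti \cite{BL}. Rigid displacement of clusters was used for classical hard discs by Richthammer \cite{Ri}. Our cluster estimate combines Agmon's weights \cite{Ag}, Hardy's inequality as used by Davies \cite{Da}, many-body localization (see \cite{Le}) and a Peierls argument. The passage from the static response to the spectrum goes back to Onsager, see Price \cite{Pr}. Lemma \ref{structure} refines the arguments of \cite{Dy,LY} and the energy localization of Lieb and Seiringer \cite{LS}, and the two-body correction is related to the backflow of Feynman and Cohen \cite{FC}.

Section \ref{sec2} fixes the setting. Section \ref{sec3} contains the cluster estimate, Section \ref{sec4} the deformation, and Section \ref{sec5} its refinement at low density. We prove (\ref{intro1}) and (\ref{intro2}) in Section \ref{sec6} and (\ref{intro3}) in Section \ref{sec7}. The Appendix shows that our containers have the usual thermodynamic limit.

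\section{Preliminaries and notation}\label{sec2}

We assume that $v\in C^2(\R^d)$ is real and even and that, for a fixed $\gamma>0$,
$$
\|v\|=\sup_{|x|\ge1}|x|^{d+\gamma}\bigl(|v|+|x||\nabla v|+|x|^2|\nabla^2v|\bigr)<\infty .
$$
Let $\Lambda_L=(-L/2,L/2)^d$. Fix a smooth non-decreasing function $W_0$ with $W_0(s)=0$ for $s\le0$ and $W_0(s)=s$ for $s\ge1$.

\begin{defn}
A container of side $L$ is a pair $(\X,W)$ of one of the following two types.

(i) The torus: $\X=\R^d/L\Z^d$ with $L\ge10$, and $W=0$. Distances are taken on the torus, and $v$ is replaced by $\sum_{z\in L\Z^d}v(\cdot+z)$.

(ii) The trap with parameters $N\in\mathbb N$ and $\lambda>0$: $\X=\R^d$, $L=\lambda N^{1/d}$, and
$$
W(x)=W_{N,\lambda}(x)=\sum_{j=1}^dW_0\bigl(|x^{(j)}|/\lambda-N^{1/d}/2\bigr),
$$
where $x^{(j)}$ are the coordinates of $x$.
\end{defn}

Let $\Omega_n=\{X\in\X^n:\ |x_i-x_j|>1\text{ for }i\ne j\}$. Let ${\mathcal D}_n$ consist of the symmetric functions (for bosons) or the antisymmetric functions (for fermions) in $H^1_0(\Omega_n)$, extended by zero, for which
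$$
h_n(\Phi)=\int|\nabla\Phi|^2+\Bigl(\sum_iW(x_i)+\sum_{i<j}v(x_i-x_j)\Bigr)|\Phi|^2\,dX
$$
is finite. On $\Omega_n$ the interaction of one particle with all the others is bounded by $C\|v\|$. The operator $H$ associated with $h_n$ has compact resolvent. We denote its lowest eigenvalue by $E_n$, with $E_0=0$ and with $E_n=\infty$ if $\Omega_n=\emptyset$.

A ground state $\Psi$ is always taken real and normalized. We write
$$
\langle F\rangle=\int F\Psi^2,\quad T=\int|\nabla\Psi|^2,\quad \tau_i=|\nabla_i\Psi|^2+\Psi^2,\quad r_i=\min_{j\ne i}|x_i-x_j| .
$$
If $F$ is real, bounded, Lipschitz and symmetric, testing the eigenvalue equation with $F^2\Psi$ gives
\begin{equation}\label{gsid}
h_n(F\Psi)-E_n\|F\Psi\|^2=\langle|\nabla F|^2\rangle .
\end{equation}

\begin{defn}
Let $\mu>0$. The number $n$, and any ground state of $n$ particles, is called $\mu$-stable if $E_n\le E_m+\mu(n-m)$ for all $0\le m\le n$.
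\end{defn}

Every minimizer of $m\mapsto E_m-\mu m$ is $\mu$-stable. Taking $m=0$, we see that a $\mu$-stable ground state satisfies
\begin{equation}\label{Tbound}
T\le E_n+C\|v\|n\le(\mu+C\|v\|)n .
\end{equation}
Unless stated otherwise, constants $C$ depend only on $d,v,\gamma,\mu$. Further dependence is shown by a subscript.

Let $E^D(N,L)$ be the ground state energy of (\ref{ham}) in $\Lambda_L$ with Dirichlet walls. We use the existence of the thermodynamic limit \cite[Section 3.5]{Ru}: there is a continuous convex function $e$ on $[0,\cp)$, with $e(0)=0$, such that
\begin{equation}\label{TL}
L^{-d}E^D(N,L)\to e(\rho)\quad\text{if } L\to\infty,\ \ N/L^d\to\rho\in[0,\cp).
\end{equation}
Here $\cp$ is the maximal number of spheres per unit volume in a packing. For a given container set
\begin{equation}\label{Gdef}
\G_N=\min_{0\le m\le N}\bigl(E_m+\mu(N-m)\bigr).
\end{equation}
Every minimizer in (\ref{Gdef}) is $\mu$-stable. The next lemma is proved in the Appendix.

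\begin{lem}\label{container}
Let $0<\rho<\cp$ and $\mu>\max\{0,e'(\rho+)\}$. For either type of container, if $L\to\infty$ and $N/L^d\to\rho$, then $L^{-d}\G_N\to e(\rho)$, and all minimizers $n$ in (\ref{Gdef}) satisfy $n/L^d\to\rho$.
\end{lem}

We often fix all particles except the $i$th and regard a wave function as a function $\psi$ of $x_i$. Let $Y$ be the set of the other centres, extended periodically in the case of the torus. The Voronoi cell of $y\in Y$ is $\{y+r\theta:\ |\theta|=1,\ 0\le r<\ell(\theta)\}$, where
\begin{equation}\label{voronoi}
\frac1{\ell(\theta)}=\max\Bigl\{0,\ \sup_{y'\in Y\setminus\{y\}}\frac{2\theta\cdot(y'-y)}{|y'-y|^2}\Bigr\}.
\end{equation}
In this cell $r=r_i$, and $\psi=0$ for $r\le1$. By a ray we mean the part of the cell with given $\theta$.

\begin{lem}\label{hardy}
Let $n\ge2$, $\Phi\in{\mathcal D}_n$, and let $U\subset\X$ be a Borel set. Then for each $i$
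\begin{align}
\int\one(x_i\in U,\ r_i<2)\frac{|\Phi|^2}{(r_i-1)^2}&\le C\int\one(\dist(x_i,U)\le1)|\nabla_i\Phi|^2,\label{hardy1}\\
\int e^{-2r_i}|\Phi|^2&\le C\int|\nabla_i\Phi|^2.\label{hardy2}
\end{align}
\end{lem}

{\bf Proof.} For (\ref{hardy1}), apply the one-dimensional Hardy inequality on each segment $1<r<\min\{2,\ell(\theta)\}$ which meets $U$. For (\ref{hardy2}), integrate the bound $|\psi(y+r\theta)|^2\le(r-1)\int_1^{\ell(\theta)}|\partial_s\psi|^2s^{d-1}ds$ against $e^{-2r}r^{d-1}dr\,d\theta$. \hfill$\Box$\\

Let $\eta_0,\eta_1$ be real Lipschitz functions on $\X$ with $\eta_0^2+\eta_1^2=1$. For $I\subset\{1,\dots,n\}$ put $\Phi_I=\Phi\prod_{i\in I}\eta_1(x_i)\prod_{i\notin I}\eta_0(x_i)$. Then $\sum_I|\Phi_I|^2=|\Phi|^2$, and the IMS formula reads
\begin{equation}\label{ims}
h_n(\Phi)=\sum_Ih_n(\Phi_I)-\sum_i\int\bigl(|\nabla\eta_0|^2+|\nabla\eta_1|^2\bigr)(x_i)|\Phi|^2 .
\end{equation}
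For almost all values of $(x_i)_{i\in I}$, the function $\Phi_I$ of the other variables belongs to ${\mathcal D}_{n-|I|}$.

\begin{lem}\label{local}
Let $n$ be $\mu$-stable and let $U\subset\X$ be a Borel set. Suppose that every $X\in\Omega_n$ has at most $K$ particles within distance $1$ of $U$. Then for all $\Phi\in{\mathcal D}_n$
$$
\sum_i\int\one(x_i\in U)|\nabla_i\Phi|^2\le h_n(\Phi)-E_n\|\Phi\|^2+CK\|\Phi\|^2 .
$$
\end{lem}

{\bf Proof.} Let $\eta_1$ and $\eta_0$ be the cosine and the sine of $\frac\pi2\min\{1,\dist(x,U)\}$. Since $W\ge0$ and $E_{n-|I|}\ge E_n-\mu|I|$,
$$
h_n(\Phi_I)\ge\sum_{i\in I}\|\nabla_i\Phi_I\|^2+\bigl(E_n-(\mu+C\|v\|)|I|\bigr)\|\Phi_I\|^2 .
$$
Moreover $\Phi_I=0$ if $|I|>K$, and $\sum_I\sum_{i\in I}\|\nabla_i\Phi_I\|^2=\sum_i\|\nabla_i(\eta_1(x_i)\Phi)\|^2$. Now use (\ref{ims}). \hfill$\Box$

\section{Clusters of nearly touching spheres}\label{sec3}

Given $0<t<1$ and $X\in\Omega_n$, join $i$ and $j$ by a bond if $|x_i-x_j|<1+t$. The connected components of this graph are called clusters. Let ${\mathcal C}_i$ be the cluster of $i$, and $s_i$ its cardinality.

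\begin{lem}\label{cluster}
There is $t\in(0,1)$, depending only on $d,v,\gamma,\mu$, such that every $\mu$-stable ground state, in any container, satisfies
\begin{align}
\sum_i\int s_i^p\,\one(s_i\ge2)\,\tau_i&\le C_pT\quad\text{for all }p\ge0,\label{cl1}\\
\sum_i\langle\one(s_i\ge2)\rangle&\le n/8.\label{cl2}
\end{align}
\end{lem}

{\bf Proof.} We may assume $n\ge2$. By (\ref{hardy1}) and (\ref{Tbound}), the left-hand side of (\ref{cl2}) is at most $Ct^2n$, so (\ref{cl2}) holds for all small $t$. We prove (\ref{cl1}) in four steps.

{\it Step 1.} Divide $\X$ into equal half-open cubes $B_z$ of diameter between $1/2$ and $1$. Each contains at most one particle. Put
$$
g_z(X)=\min_{i\ne j}\bigl(|x_i-x_j|-1+\dist(x_i,B_z)\bigr).
$$
This function is symmetric, Lipschitz and positive on $\Omega_n$. Almost everywhere its gradient is that of a minimizing term, so $|\nabla g_z|^2\le5$. If $g_z<1$, both members $l$ of a minimizing pair satisfy $r_l-1\le g_z$ and $\dist(x_l,B_z)\le3$.

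Let $A$ be a finite set of indices, $z_0\in A$ and $U=\bigcup_{z\in A}B_z$. For parameters $\alpha>0$ and $0<t<t_0<1$ define
$$
F=\prod_{z\in A}\max\Bigl\{1,\frac{t_0}{\max\{g_z,t\}}\Bigr\}^{\alpha},\qquad \Phi=e^{-g_{z_0}}F\Psi,\qquad\Gamma=(t_0/t)^\alpha .
$$
Let $\nu(X)$ be the number of $z\in A$ with $g_z<t_0$, and let
$$
{\mathcal Y}=\sum_i\one(\dist(x_i,U)\le3,\ r_i<2)\,(r_i-1)^{-2}.
$$
A particle is within distance $3$ of at most $C$ cubes. Hence
\begin{equation}\label{weights}
|\nabla\log F|^2\le C\alpha^2{\mathcal Y},\qquad \nu\le Ct_0^2{\mathcal Y}.
\end{equation}
The constants in this proof do not depend on $\alpha,t,t_0,A$.

{\it Step 2.} Let ${\mathcal K}=\sum_i\int\one(\dist(x_i,U)\le4)|\nabla_i\Phi|^2$. By (\ref{hardy1}), $\int{\mathcal Y}\Phi^2\le C{\mathcal K}$. By Lemma \ref{local}, (\ref{gsid}) and (\ref{weights}),
$$
{\mathcal K}\le\int|\nabla\log F-\nabla g_{z_0}|^2\Phi^2+C|A|\|\Phi\|^2\le C\alpha^2{\mathcal K}+C|A|\|\Phi\|^2 .
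$$
Fix $\alpha$ so small that the term $C\alpha^2{\mathcal K}$ can be absorbed. Then
\begin{equation}\label{Kbound}
{\mathcal K}+\int{\mathcal Y}\Phi^2\le C|A|\|\Phi\|^2 .
\end{equation}

{\it Step 3.} By (\ref{weights}) and (\ref{Kbound}) we can fix $t_0$, independently of $t$ and $A$, so that $\int\nu\Phi^2\le\frac14|A|\|\Phi\|^2$. At least half of the mass of $\Phi^2$ then lies in $\{\nu\le|A|/2\}$, where $F^2\le\Gamma^{|A|}$. Therefore
$$
\|\Phi\|^2\le2\Gamma^{|A|}\langle e^{-2g_{z_0}}\rangle .
$$
On the open set ${\mathcal E}_A=\{X\in\Omega_n:\ g_z<t\text{ for all }z\in A\}$ we have $\Psi=\Gamma^{-|A|}e^{g_{z_0}}\Phi$ and $g_{z_0}<1$. Thus (\ref{Kbound}) gives
\begin{equation}\label{animal}
\int_{{\mathcal E}_A}\sum_{i:\,x_i\in U}\tau_i\le C|A|\Gamma^{-2|A|}\|\Phi\|^2\le C|A|\Gamma^{-|A|}\langle e^{-2g_{z_0}}\rangle .
\end{equation}

{\it Step 4.} Call two cubes adjacent if their distance is at most $2$. This graph has bounded degree, so at most $C^s$ connected sets of $s$ cubes contain a given cube. A cluster of $X$ of size $s\ge2$ occupies a connected set $A$ of $s$ cubes, and then $X\in{\mathcal E}_A$. By (\ref{animal}), the left-hand side of (\ref{cl1}) is at most
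$$
\sum_{s\ge2}s^{p+1}C^s\Gamma^{-s}\sum_z\langle e^{-2g_z}\rangle .
$$
Choose $t$ so small that $\Gamma\ge2C$. Finally $\sum_ze^{-2g_z}\le C\sum_ie^{-2r_i}$, and (\ref{hardy2}) completes the proof. \hfill$\Box$\\

From now on $t$ is the number given by Lemma \ref{cluster}.

\section{Deformations of the configuration space}\label{sec4}

\begin{defn}
A smooth field $\xi=(\xi_1,\dots,\xi_n):\X^n\to\R^{dn}$ is admissible if it commutes with permutations of the particles, has bounded first and second derivatives, and for some $t'>0$ satisfies $\xi_i=\xi_j$ whenever $|x_i-x_j|\le1+t'$.
\end{defn}

No uniformity in $n$ is required here, because the deformation parameter $\delta$ will tend to zero at fixed $n$.

Let $\xi$ be admissible, let $M$ be its Jacobian matrix, and let $J=\det(1+\delta M)$. For small $|\delta|$ the map $X\mapsto X+\delta\xi$ is a diffeomorphism of $\X^n$. It preserves $x_i-x_j$ if $|x_i-x_j|\le1+t'$. Since $|\xi_i-\xi_j|\le C_\xi|x_i-x_j|$, it keeps all larger distances above $1$. Hence it maps $\Omega_n$ onto itself, and
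\begin{equation}\label{transport}
\Psi_\delta(X+\delta\xi(X))=J(X)^{-1/2}\Psi(X)
\end{equation}
defines a normalized element of ${\mathcal D}_n$. We have
\begin{equation}\label{pullback}
J\,|(\nabla\Psi_\delta)(X+\delta\xi)|^2=\bigl|(1+\delta M^{\top})^{-1}\bigl(\nabla\Psi-\tfrac12\Psi\nabla\log J\bigr)\bigr|^2
\end{equation}
and $\log J=\delta\tr M-\frac12\delta^2\tr M^2+\cdots$. The coefficient of $\delta^2$ in (\ref{pullback}) is therefore $\q[\xi,\Psi]=\sum_l\q_l$, where
\begin{equation}\label{qdef}
\begin{split}
\q_l&=|V_l|^2+2(M\nabla\Psi)_l\cdot V_l+\tfrac12\Psi\,\nabla_l\Psi\cdot\nabla_l\tr M^2,\\
V_l&=(M^{\top}\nabla\Psi)_l+\tfrac12\Psi\,\nabla_l\tr M .
\end{split}
\end{equation}
So the sum of the kinetic and interaction energies of $\Psi_\delta$ has an expansion $A_0+A_1\delta+Q(\xi)\delta^2+o(\delta^2)$ with
\begin{equation}\label{Qdef}
Q(\xi)=\int\q[\xi,\Psi]+\frac12\sum_{i<j}\bigl\langle(\xi_i-\xi_j)\cdot\nabla^2v(x_i-x_j)(\xi_i-\xi_j)\bigr\rangle .
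\end{equation}

We now lift a smooth field $u:\X\to\R^d$ to an admissible field. Fix a smooth function $\varphi$ with values in $[0,1]$, equal to $1$ on $[0,1+t/3]$ and to $0$ on $[1+2t/3,\infty)$. Given $X$, form a random graph on $\{1,\dots,n\}$ by joining each pair $i,j$ independently with probability $\varphi(|x_i-x_j|)$. Let $K_i$ be the component of $i$, and set
\begin{equation}\label{lift}
\Pi_{ij}(X)=\mathbb E\,\frac{\one(j\in K_i)}{|K_i|},\qquad \xi^0_i(X)=\sum_j\Pi_{ij}(X)\,u(x_j).
\end{equation}

\begin{lem}\label{liftlem}
Let $|\nabla u|\le\kappa$ and $|\nabla^2u|\le\kappa'$. Then $\xi^0$ is admissible, $|\xi_i^0|\le\sup|u|$, and $\xi^0_i=u(x_i)$ if $s_i=1$. Every $\mu$-stable ground state satisfies
\begin{equation}\label{displ}
\sum_i\langle|\xi^0_i-u(x_i)|^p\rangle\le C\kappa^pT,\qquad p=1,2,
\end{equation}
and
\begin{equation}\label{Qrough}
Q(\xi^0)\le\frac14\sum_i\langle|\nabla\dv u(x_i)|^2\rangle+C\bigl(\kappa\kappa'\sqrt{nT}+(\kappa+\kappa')^2T+\|v\|\kappa^2n\bigr).
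\end{equation}
\end{lem}

{\bf Proof.} The rows of $\Pi$ are probability vectors. Rows $i$ and $j$ coincide if $|x_i-x_j|\le1+t/3$, and $\Pi_{ij}=0$ if $|x_i-x_j|>2n$. Each entry is affine in each of the numbers $\varphi(|x_l-x_m|)$ and lies in $[0,1]$ for all values of these numbers in $[0,1]$. Its first and second derivatives with respect to them are therefore bounded by $2$. Together with
\begin{equation}\label{diff}
\xi^0_i-u(x_i)=\sum_j\Pi_{ij}\,\bigl(u(x_j)-u(x_i)\bigr)
\end{equation}
this proves the first assertions.

Near a point of $\Omega_n$, the matrix $\Pi$ is block diagonal with respect to the clusters of that point, and each block depends only on the particles of its cluster. Each particle has at most $C$ bonds. So all first and second partial derivatives of $\Pi_{ij}$ are bounded by $C$ on $\Omega_n$. Since ${\mathcal C}_i$ has diameter at most $2s_i$, (\ref{diff}) gives $|\xi^0_i-u(x_i)|\le2\kappa s_i$, and (\ref{displ}) follows from (\ref{cl1}).

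Formula (\ref{diff}) also shows that the first and second partial derivatives of $\xi^0_i$ are bounded by $C(\kappa+\kappa')s_i^2$. Hence, with an absolute exponent $p$,
$$
|\q_l|\le C(\kappa+\kappa')^2s_l^p\sum_{i\in{\mathcal C}_l}\tau_i .
$$
By (\ref{cl1}), the indices with $s_l\ge2$ contribute at most $C(\kappa+\kappa')^2T$ to (\ref{Qdef}). If $s_l=1$, the corresponding block of $M$ is $\nabla u(x_l)$, and
\begin{equation}\label{single}
\q_l\le\tfrac14|\nabla\dv u(x_l)|^2\Psi^2+C\kappa\kappa'|\Psi||\nabla_l\Psi|+C\kappa^2|\nabla_l\Psi|^2 .
\end{equation}
We sum this using the Cauchy--Schwarz inequality. Finally,
$$
|\xi_i^0-\xi_j^0|\le\kappa|x_i-x_j|+|\xi_i^0-u(x_i)|+|\xi_j^0-u(x_j)| .
$$
By the decay of $\nabla^2v$, (\ref{displ}) and (\ref{Tbound}), the last term of (\ref{Qdef}) is at most $C\|v\|\kappa^2n$. \hfill$\Box$

\section{The case of low density}\label{sec5}

In this section $d=3$, $v=0$, $\mu=1$ and the particles are bosons, so constants $C$ are absolute. We use two known results \cite{Dy,LY}, see \cite[Chapter 2]{LSSY}. As $\rho=N/L^3\to0$,
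\begin{equation}\label{dyson}
E_N\le(4\pi+o(1))\rho N\ \text{ on the torus},\qquad e(\rho)=(4\pi+o(1))\rho^2 ,
\end{equation}
where the first bound is uniform in $N$.

\begin{lem}\label{insert}
On the torus, $N$ is $1$-stable whenever $\rho=N/L^3$ is small enough.
\end{lem}

{\bf Proof.} Clearly $E_1=E_0=0$. Let $\Psi$ be a ground state of $m$ particles, $1\le m<N$, and let $\Phi(X,y)=\Psi(X)\min\{1,(\min_i|y-x_i|-1)_+\}$. By (\ref{gsid}), the Rayleigh quotient of $\Phi$ is at most $E_m+Cm/(L^3-Cm)\le E_m+1$. The symmetric function $(\sum_\pi|\Phi\circ\pi|^2)^{1/2}$, where $\pi$ runs over all permutations, has no larger quotient. Hence $E_{m+1}\le E_m+1$. \hfill$\Box$

\begin{defn}
A dilute sequence is a sequence of containers of side $L$, integers $N\to\infty$, and $1$-stable ground states of $n\le N$ particles, such that $\rho=N/L^3\to0$ and
$$
T\le(4\pi+o(1))\rho N,\qquad\sum_i\langle\one(x_i\in\Lambda_L)\rangle=(1-o(1))N .
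$$
\end{defn}

Let $f(r)=1-1/r$ for $r>1$, regarded also as a radial function on $\R^3$. Put
$$
Z_i=\nabla_i\Psi-\Psi\,\nabla_i\log f(r_i).
$$
Let $\one_i^R$ be the indicator that at least two other particles lie within distance $R$ of $x_i$.

\begin{lem}\label{structure}
For every dilute sequence and every fixed $R\ge2$,
\begin{align}
\sum_i\int\one(r_i<R)|Z_i|^2&=o(\rho N),\label{st1}\\
\sum_i\int\one(r_i\ge R)|\nabla_i\Psi|^2&\le(C/R+o(1))\rho N,\label{st2}\\
\sum_i\int\one_i^R\,\tau_i&=o(\rho N).\label{st3}
\end{align}
\end{lem}

{\bf Proof.} {\it Step 1.} We use the coordinates (\ref{voronoi}). Since $r^2f'=1$ and $\psi^2=o(r-1)$ as $r\downarrow1$, integration by parts on a ray gives, for $1<b\le\ell(\theta)$,
\begin{equation}\label{ray}
\int_1^b|\partial_r\psi|^2r^2dr=\int_1^b\Bigl|\partial_r\psi-\frac{f'}f\psi\Bigr|^2r^2dr+\frac{\psi(y+b\theta)^2}{f(b)} .
\end{equation}
For $b>0$ define the excess of the cell of $y$ by
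$$
{\mathcal X}_y(b)=\int_{\rm cell}|\nabla\psi|^2-\int_{\{\ell(\theta)>b\}}\psi(y+b\theta)^2d\theta .
$$
It is non-negative. By (\ref{ray}), for $b>1$ it dominates each of the following:
\begin{itemize}
\item[(a)] the integral over the cell of the angular part of $|\nabla\psi|^2$;
\item[(b)] the integral of $|\nabla\psi|^2$ over the rays with $\ell\le b$, and over the part $r>b$ of the cell;
\item[(c)] the integral of $|Z_i|^2$ over the part $r<b$ of the cell.
\end{itemize}
Sum ${\mathcal X}_y(b)$ over the cells, integrate over the other particles and sum over $i$. Call the result ${\mathcal X}(b)$. For every $B>0$,
\begin{equation}\label{mean}
\frac3{B^3}\int_0^B{\mathcal X}(b)b^2db=T-\frac3{B^3}\sum_i\langle\one(r_i<B)\rangle .
\end{equation}

{\it Step 2.} We show that ${\mathcal X}(b)=o(\rho N)$ for a suitable sequence $b\to\infty$, by the cell method of \cite{LY}. Fix $\varepsilon\in(0,1)$ and an integer $m\ge1/\varepsilon$. Divide $\Lambda_L$ into equal cubes of side $D$, where $\rho D^3\to m$. Let $B=\alpha D$, with $\alpha>0$ chosen below.

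For $j$ points in the unit cube, let $U_j$ be $3\alpha^{-3}$ times the number of points which have another one at distance less than $\alpha$. Let $a_j$ be the lowest Neumann eigenvalue of $D^{-2}(-\varepsilon\Delta+D^{-1}U_j)$ on $(0,1)^{3j}$, with no hard core and no symmetry imposed, and let $a_0=0$. The potential $U_j$ is bounded and $D\to\infty$. So first order perturbation theory gives $D^3a_j\to\int U_j$ for fixed $j$. Moreover $\int U_j\to4\pi j(j-1)$ as $\alpha\to0$. Fix $\alpha$ so that eventually
$$
D^3a_j\ge4\pi(1-\varepsilon)j(j-1),\qquad 0\le j\le4m .
$$
The potentials $U_j$ are non-negative and superadditive under splitting the points into groups. Hence $a_j\ge\lfloor j/(4m)\rfloor a_{4m}\ge ja_{4m}/(8m)$ for $j>4m$. Since $j(j-1)\ge(2m-1)j-m^2$, in both cases
$$
D^3a_j\ge4\pi(1-\varepsilon)\bigl((2m-1)j-m^2\bigr).
$$
Decompose the configuration space according to the cubes occupied by the particles, and discard the terms belonging to particles outside $\Lambda_L$. There are $(1+o(1))N/m$ cubes, so
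$$
\varepsilon T+\frac3{B^3}\sum_i\langle\one(r_i<B)\rangle\ge\bigl(4\pi(1-\varepsilon)(1-1/m)-o(1)\bigr)\rho N .
$$
Thus (\ref{mean}) is eventually at most $C\varepsilon\rho N$, and ${\mathcal X}(b)\le C\varepsilon\rho N$ for some $b\in(B/2,B)$. As $B\to\infty$ and $\varepsilon$ is arbitrary, the claim follows. We fix such a sequence $b$ and assume $b>4R$.

{\it Step 3.} Estimate (\ref{st1}) follows from (c). On each ray, $\psi^2\le\int_1^\ell|\partial_r\psi|^2r^2dr$ by (\ref{ray}), and $f'/f\le2r^{-2}$ for $r\ge2$. Hence $\sum_i\langle\one(r_i\ge R)(f'/f)^2(r_i)\rangle\le4T/R$. Together with (b) and (c) this proves (\ref{st2}).

{\it Step 4.} If $\one_i^R=1$, then $x_i$ lies in the part $r\le R$ of the cell of some $y$ for which there is $y'\in Y$ with $0<|y-y'|\le2R$. To prove (\ref{st3}) it suffices to show that for such a cell
\begin{equation}\label{cellclaim}
\int_{{\rm cell}\cap\{r\le R\}}\bigl(\psi^2+|\nabla\psi|^2\bigr)\le C_R{\mathcal X}_y(b).
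\end{equation}
By (b) and the Dirichlet condition at $r=1$, the integral of $\psi^2+|\nabla\psi|^2$ over the rays with $\ell\le4R$ is at most $C_R{\mathcal X}_y(b)$.

For the other rays let $\Xi(\theta)=\min\{1,(2-4R/\ell(\theta))_+\}$. It equals $0$ if $\ell\le2R$ and $1$ if $\ell\ge4R$. The points of $Y$ are $1$-separated, so by (\ref{voronoi}) the function $\Xi$ is $8R$-Lipschitz. Also by (\ref{voronoi}), it vanishes on the cap $\theta\cdot(y'-y)\ge|y'-y|/2$. For $1<r<2R$, Poincar\'e's inequality on the sphere, applied to $\Xi\psi$, gives
$$
\int_{\{\ell>4R\}}\psi^2d\theta\le C\int_{\{\ell>2R\}}|\nabla_\theta\psi|^2d\theta+C_R\int_{\{2R<\ell<4R\}}\psi^2d\theta .
$$
Integrate in $r$ and use (a) and the bound on the short rays. It follows that the integral of $\psi^2$ over $\{\ell>4R,\ r<2R\}$ is at most $C_R{\mathcal X}_y(b)$. Finally, apply (\ref{ray}) on these rays with the endpoint averaged over $(R,2R)$, and use (c). This bounds the radial derivative and proves (\ref{cellclaim}). \hfill$\Box$\\

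Next we construct a deformation of an isolated pair which almost preserves the profile $f$. For a symmetric $3\times3$ matrix $S$ put
$$
q(S)=\tfrac12\bigl((\tr S)^2+\tr S^2\bigr)\ge0 .
$$
Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\begin{lem}\label{twobody}
For each $R\ge12$ there is a smooth field $w(x;S)$ on $\R^3$, odd in $x$ and linear in $S$, such that $w=0$ for $|x|\le1+1/R$, $w=Sx$ for $|x|\ge R/2$, and
$$
\Bigl|\int_{1<|x|<R}\q[w,f]\,dx-4\pi q(S)\Bigr|\le C|S|^2/R .
$$
\end{lem}

{\bf Proof.} Let $r=|x|$, $\sigma=\tr S$, $S_0=S-\sigma/3$ and $\vartheta_R=1-\vartheta(4r/R)$. Set
\begin{align*}
w={}&\frac\sigma3\,\vartheta(R(r-1))\,(r-\vartheta_R)\frac xr\\
&+\frac13\bigl(1+\vartheta_R(f^{-2}-1)\bigr)\curl\bigl(\vartheta(r-1)\,S_0x\times x\bigr),
\end{align*}
where the second term is zero for $r\le2$. Since $\curl(S_0x\times x)=3S_0x$, only the integral estimate needs proof.

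Let $f_\delta$ be the transport of $f$ by $x+\delta w$, as in (\ref{transport}). It vanishes at $r=1$. For large $r$ it equals $c_\delta f((1+\delta S)^{-1}x)$, where
$$
c_\delta^2=\det(1+\delta S)^{-1}=1-\sigma\delta+q(S)\delta^2+O(\delta^3).
$$
The function $f$ is harmonic, and $f_\delta-c_\delta f$ vanishes at $r=1$ and at infinity. Hence
$$
\int_{r>1}|\nabla f_\delta|^2=4\pi c_\delta^2+\int_{r>1}|\nabla(f_\delta-c_\delta f)|^2 .
$$
Comparing the coefficients of $\delta^2$, we obtain
$$
\int_{r>1}\q[w,f]=4\pi q(S)+\int_{r>1}|\nabla g|^2,
$$
where
$$
g=w\cdot\nabla f+\tfrac12(\dv w-\sigma)f=\frac{\dv(f^2w)-\sigma f^2}{2f}.
$$

For $1+2/R\le r\le R/4$ we have $g=0$, because $\dv(f^2(r-1)x/r)=3f^2$. For $1<r<1+2/R$ we have $f\le2/R$, $|w|+|\nabla w|\le C|S|$ and $|\nabla^2w|\le CR|S|$, so $|\nabla g|\le C|S|$. For $r>R/4$ we have $|\nabla^j(w-Sx)|\le C|S|r^{-j}$ for $j\le2$, so $|\nabla g|\le C|S|r^{-2}$. Thus $\int|\nabla g|^2\le C|S|^2/R$. Finally $|\q[w,f]|\le C|S|^2r^{-4}$ for $r>R$. \hfill$\Box$\\

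Suppose now that $\nabla u$ is symmetric, that the derivatives of $u$ of orders $1,2,3$ are bounded, and that $R\ge12$ and $L\ge20R$. Put $\beta(x;S)=w(x;S)-(1-\varphi(|x|))Sx$. This field vanishes for $|x|\le1+\min\{t/3,1/R\}$ and for $|x|\ge R/2$. With $\bar x_{ij}$ the midpoint of $x_i$ and $x_j$, define $\xi^R=\xi^0+\zeta$ by
\begin{equation}\label{zeta}
\zeta_i=\frac12\sum_{j\ne i}\beta\bigl(x_i-x_j;\nabla u(\bar x_{ij})\bigr)\prod_{l\ne i,j}\vartheta\bigl(|x_l-\bar x_{ij}|/R\bigr).
\end{equation}
If $r_i\le1+\min\{t/3,1/R\}$, then every term of (\ref{zeta}) vanishes, through either $\beta$ or the product. Hence $\xi^R$ is admissible. If $|\nabla u|\le\kappa$, then $|\zeta_i|\le C_R\kappa\one(r_i<R)$ on $\Omega_n$. So (\ref{displ}) and (\ref{hardy2}) give
\begin{equation}\label{displR}
\sum_i\langle|\xi^R_i-u(x_i)|^p\rangle\le C_R\kappa^pT,\qquad p=1,2 .
\end{equation}

\begin{lem}\label{sharp}
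Along a dilute sequence, let $u$ be smooth fields with symmetric $\nabla u$ such that $|\nabla u|\le\kappa$ and $|\nabla^2u|,|\nabla^3u|\le\kappa'=o(\kappa)$. Then for each fixed $R\ge12$
\begin{align*}
Q(\xi^R)\le{}&\frac14\sum_i\langle|\nabla\dv u(x_i)|^2\rangle+\sum_i\int q(\nabla u(x_i))|\nabla_i\Psi|^2\\
&+\bigl(CR^{-1/2}+o(1)\bigr)(\kappa'^2+\kappa^2\rho)N .
\end{align*}
\end{lem}

{\bf Proof.} Call a particle $l$ {\it free} if $r_l\ge R$ and $\one_l^{3R}=0$. Call a pair $i,j$ {\it isolated} if $|x_i-x_j|<R$ and no other particle lies within distance $5R$ of $\bar x_{ij}$. Call the remaining particles {\it crowded}. A crowded particle $l$ has $\one_l^{6R}=1$.

The term of (\ref{zeta}) with indices $i,j$ can depend locally on a third particle only if both $x_i$ and $x_j$ are within distance $3R$ of it. Hence each free particle and each isolated pair forms a separate block: locally its components of $\xi^R$ depend only on its own variables, and no other component depends on them.

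{\it Step 1.} Free particles satisfy (\ref{single}). By (\ref{st2}), the last two terms of (\ref{single}) contribute at most
$$
(CR^{-1/2}+o(1))\kappa\kappa'\sqrt\rho\,N+(C/R+o(1))\kappa^2\rho N ,
$$
which is within the stated error.

{\it Step 2.} Let $l$ be crowded. The first and second derivatives of $\zeta_i$ are bounded by $C_R\kappa$ and involve only particles within distance $3R$ of $x_i$. They vanish unless $s_i\le2$, in which case all entries of $M$ in the rows and columns of $i$ are bounded by $C_R\kappa$. Insert this and the bounds for $\xi^0$ from the proof of Lemma \ref{liftlem} into (\ref{qdef}), using $\nabla_l\tr M^2=2\tr(M\nabla_lM)$. With an absolute exponent $p$ we get
$$
|\q_l|\le C_R\kappa^2\Bigl(s_l^p\sum_{i\in{\mathcal C}_l}\tau_i+\sum_{i:\,|x_i-x_l|\le3R}\tau_i\Bigr).
$$
Every $i$ occurring here has $\one_i^{9R}=1$. So the crowded particles contribute at most $C_R\kappa^2\sum_i\int s_i^{p+1}\one_i^{9R}\tau_i$. This is $o(\kappa^2\rho N)$. Indeed, the terms with $s_i=1$ are covered by (\ref{st3}), and the others by (\ref{st3}), (\ref{cl1}) and the Cauchy--Schwarz inequality.

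{\it Step 3.} Let $i,j$ be isolated, and use the variables $x=x_i-x_j$ and $\bar x=\bar x_{ij}$. Fix $\bar x$ and the other particles. Then $x$ ranges over the whole shell $\Sigma=\{1<|x|<R\}$, and $r_i=r_j=|x|$. Put
$$
a^2=\int_\Sigma\bigl(|\nabla_i\Psi|^2+|\nabla_j\Psi|^2\bigr)dx,\qquad z^2=\int_\Sigma\bigl(|Z_i|^2+|Z_j|^2\bigr)dx .
$$
We have $f\nabla_x(\Psi/f)=\frac12(Z_i-Z_j)$. Poincar\'e's inequality on $\{2<|x|<R\}$ and the radial Hardy inequality with weight $(r-1)^2$ give $\inf_{c\in\R}\|h-c\|\le C_R\|f\nabla h\|$ in $L^2(\Sigma)$. So there is $c$ with $\|\Psi/f-c\|\le C_Rz$, and consequently
\begin{equation}\label{profile}
\|\Psi-cf\|+\|\nabla_i\Psi-c\nabla f\|+\|\nabla_j\Psi+c\nabla f\|\le C_Rz .
\end{equation}
In particular $\bigl|a-|c|\sqrt{8\pi(1-1/R)}\bigr|\le C_Rz$.

The components $\xi_i^R$ and $\xi_j^R$ are
$$
\frac{u(x_i)+u(x_j)}2\pm\frac12\Bigl((1-\varphi(|x|))\bigl(u(x_i)-u(x_j)\bigr)+\beta(x;\nabla u(\bar x))\Bigr).
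$$
Replace $u$ by its affine Taylor polynomial $\tilde u$ at the fixed midpoint, and let $S=\nabla\tilde u$. The components become $\tilde u(\bar x)\pm\frac12w(x;S)$, and their first and second derivatives change by at most $C_R\kappa'$. Now $\q_i+\q_j$ is a quadratic form in $(\Psi,\nabla_i\Psi,\nabla_j\Psi)$. Its coefficients are bounded by $C_R\kappa^2$, and the replacement changes them by at most $C_R\kappa\kappa'$.

For the new field the variables $\bar x$ and $x$ separate, and the Jacobian in $\bar x$ is constant. Also $|\nabla_i\Phi|^2+|\nabla_j\Phi|^2=2|\nabla_x\Phi|^2+\frac12|\nabla_{\bar x}\Phi|^2$ for every $\Phi$. By (\ref{pullback}), the new form therefore takes the value $2c^2\q[w,f]$ at $(cf,c\nabla f,-c\nabla f)$. Lemma \ref{twobody} and (\ref{profile}) yield
$$
\int_\Sigma(\q_i+\q_j)\,dx\le\bigl(q(S)+C\kappa^2/R\bigr)a^2+C_R\bigl(\kappa\kappa'a^2+\kappa^2az+\kappa^2z^2\bigr).
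$$
The number $q(S)$ differs from $q(\nabla u(x_i))$ and $q(\nabla u(x_j))$ by at most $C_R\kappa\kappa'$.

Integrate over the remaining variables and sum over the pairs. A particle belongs to at most one isolated pair. So the terms $a^2$ add up to at most $T$, and the terms $z^2$ add up to $o(\rho N)$ by (\ref{st1}). Since $q\ge0$, the lemma follows. \hfill$\Box$

\section{Estimates for the excitation spectrum}\label{sec6}

In this section we consider $N\ge1$ bosons on the torus, with $E_N<\infty$. Let $\Psi$ be any translation invariant ground state. One is obtained by averaging the modulus of a ground state over all translations. Its particle density and its kinetic energy density are constant in space.

For $k\in\frac{2\pi}L\Z^d\setminus\{0\}$, let $\omega(k)$ be the bottom of the spectrum of $H-E_N$ in the subspace of total momentum $k$. Complex conjugation shows that $\omega(k)=\omega(-k)$. Let $F=\sum_i\cos(k\cdot x_i)$, and let $\nu_k$ be the spectral measure of $H-E_N$ for the vector $F\Psi$. The static density response is
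$$
\chi(k)=\frac2N\int\frac{d\nu_k(s)}s\in(0,\infty].
$$
The vector $F\Psi$ has only the momenta $\pm k$, so $\nu_k$ is supported in $[\omega(k),\infty)$. By (\ref{gsid}), $\int s\,d\nu_k=N|k|^2/2$. Hence
\begin{equation}\label{onsager}
\omega(k)^2\le|k|^2/\chi(k).
\end{equation}

The next lemma is a version of Bogoliubov's inequality which involves only the form domain.

\begin{lem}\label{response}
If $\xi$ is admissible and $\chi(k)<\infty$, then
$$
\langle\xi\cdot\nabla F\rangle^2\le2N\chi(k)\,Q(\xi).
$$
\end{lem}

{\bf Proof.} Let $\Phi_\delta=\Psi_\delta-\Psi$. Since $\Psi\in H^1$, we have $\|\Phi_\delta\|=O(\delta)$. Since $\Psi$ is a ground state, the first variation of the energy vanishes, and
$$
\|(H-E_N)^{1/2}\Phi_\delta\|^2=h_N(\Psi_\delta)-E_N=\delta^2Q(\xi)+o(\delta^2).
$$
Expanding both sides of $\int F\Psi_\delta^2=\langle F(X+\delta\xi)\rangle$ gives
$$
\delta\langle\xi\cdot\nabla F\rangle=2\int F\Psi\,\Phi_\delta+O(\delta^2).
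$$
By the spectral theorem, the last integral is at most $(N\chi(k)/2)^{1/2}\|(H-E_N)^{1/2}\Phi_\delta\|$ in absolute value. Let $\delta\to0$. \hfill$\Box$\\

We apply this lemma to the lifts of $u(x)=\frac k{|k|}\sin(k\cdot x)$. Here $\nabla u$ is symmetric, $|\nabla^ju|\le|k|^j$, and by translation invariance
\begin{equation}\label{averages}
\begin{gathered}
\sum_i\langle u(x_i)\cdot\nabla_iF\rangle=-\frac{N|k|}2,\qquad\frac14\sum_i\langle|\nabla\dv u(x_i)|^2\rangle=\frac{N|k|^4}8,\\
\sum_i\int q(\nabla u(x_i))|\nabla_i\Psi|^2=\frac{|k|^2T}2 .
\end{gathered}
\end{equation}

\begin{thm}\label{linthm}
Let $d\ge2$ and $\mu>0$. There is $C$, depending only on $d,v,\gamma,\mu$, such that for all $L\ge10$, all $\mu$-stable $N\ge1$ and all $k\in\frac{2\pi}L\Z^d\setminus\{0\}$,
$$
\omega(k)^2\le\frac{|k|^2}{\chi(k)}\le C|k|^2\Bigl(|k|^2+\frac{|E_N|}N+\|v\|\Bigr).
$$
In particular (\ref{intro2}) holds. If $0<\rho<\cp$ and $\mu>\max\{0,e'(\rho+)\}$, then there are $\mu$-stable numbers $N_L$ with $N_L/L^d\to\rho$ as $L\to\infty$.
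\end{thm}

{\bf Proof.} By Lemma \ref{liftlem}, $|\xi_i^0-u(x_i)|\le2\cdot\one(s_i\ge2)$. Hence
\begin{equation}\label{comm}
\Bigl|\langle\xi^0\cdot\nabla F\rangle+\frac{N|k|}2\Bigr|\le2|k|\sum_i\langle\one(s_i\ge2)\rangle,
\end{equation}
and $|\langle\xi^0\cdot\nabla F\rangle|\ge N|k|/4$ by (\ref{cl2}). By (\ref{Qrough}) and (\ref{Tbound}),
$$
Q(\xi^0)\le C|k|^2\bigl(N|k|^2+|E_N|+\|v\|N\bigr).
$$
Apply Lemma \ref{response} and (\ref{onsager}). Estimate (\ref{intro2}) follows because $|E_N|\le CN$. The last assertion is contained in Lemma \ref{container}. \hfill$\Box$

\begin{thm}\label{bogthm}
Let $d=3$ and $v=0$. For every $\varepsilon>0$ there is $\rho_\varepsilon>0$ such that
\begin{equation}\label{bogest}
\omega(k)^2\le\frac{|k|^2}{\chi(k)}\le(1+\varepsilon)\bigl(|k|^4+16\pi\rho|k|^2\bigr)
\end{equation}
for all $N\ge1$ and $L$ with $\rho=N/L^3\le\rho_\varepsilon$, and all $k\in\frac{2\pi}L\Z^3\setminus\{0\}$.
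\end{thm}

{\bf Proof.} The first inequality is (\ref{onsager}). Suppose that the second fails along a sequence with $\rho\to0$. Then $\chi(k)<\infty$. By Lemma \ref{insert} and (\ref{dyson}), $N$ is eventually $1$-stable and $T\le(4\pi+o(1))\rho N$. After passing to a subsequence, one of two cases occurs.

Suppose first that $|k|^2/\rho\to\infty$. Then (\ref{Qrough}) gives $Q(\xi^0)\le(1+o(1))N|k|^4/8$. By (\ref{comm}) and (\ref{cl1}), $\langle\xi^0\cdot\nabla F\rangle=-(1+o(1))N|k|/2$. Lemma \ref{response} gives $|k|^2/\chi(k)\le(1+o(1))|k|^4$, a contradiction.

Suppose next that $|k|^2/\rho$ is bounded. Then $k\to0$. Since $|k|\ge2\pi/L$, also $N=\rho L^3\to\infty$. We thus have a dilute sequence, and Lemma \ref{sharp} applies with $\kappa=|k|$ and $\kappa'=|k|^2$. By (\ref{averages}),
$$
Q(\xi^R)\le\bigl(1+CR^{-1/2}+o(1)\bigr)\frac N8\bigl(|k|^4+16\pi\rho|k|^2\bigr).
$$
By (\ref{displR}), $\langle\xi^R\cdot\nabla F\rangle=-(1+o(1))N|k|/2$. If $R$ is chosen large enough, Lemma \ref{response} now gives (\ref{bogest}), again a contradiction. \hfill$\Box$\\

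By scaling, for spheres of diameter $a$ the theorem holds with $16\pi\rho a$ in place of $16\pi\rho$, provided that $\rho a^3\le\rho_\varepsilon$.

\section{Estimates for the compressibility}\label{sec7}

In this section the container is the trap, and the particles are bosons or fermions. We regard (\ref{Gdef}) as a function $\G_N(\lambda)$. It is continuous, because locally in $\lambda$ we have $|W_{N,\lambda'}-W_{N,\lambda}|\le C_{N,\lambda}|\lambda'-\lambda|(1+W_{N,\lambda})$.

Let $0<\rho_1<\cp$ and $\mu>\max\{0,e'(\rho_1+)\}$. By Lemma \ref{container},
\begin{equation}\label{Glimit}
N^{-1}\G_N(\lambda)\to\G(\lambda)=e(\rho)/\rho,\qquad\rho=\lambda^{-d},
\end{equation}
locally uniformly for $\lambda>\rho_1^{-1/d}$. The pressure $P=\rho e'-e$ is defined almost everywhere. In the sense of distributions,
\begin{equation}\label{GP}
P'=\rho e''\ge0,\qquad\lambda\G'=-d\,\frac P\rho,\qquad\lambda^2\G''=d^2P'-d(d-1)\frac P\rho .
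\end{equation}

For a continuous function $G$ put
$$
\overline D^2G(\lambda)=\limsup_{h\to0}h^{-2}\bigl(G(\lambda+h)+G(\lambda-h)-2G(\lambda)\bigr).
$$
We use Schwarz's lemma: if $\overline D^2G\le K$ at every point of an open interval, then $G''\le K$ there in the sense of distributions. Indeed, for $K'>K$ the sum of $G-K'\lambda^2/2$ and an affine function has no local minimum, so $G-K'\lambda^2/2$ is concave.

\begin{lem}\label{second}
Let $n$ be a minimizer in (\ref{Gdef}) for the parameter $\lambda$, and let $\Psi$ be a corresponding ground state. If $\xi$ is admissible and $\xi-X$ is bounded, then
$$
\lambda^2\,\overline D^2\G_N(\lambda)\le2Q(\xi)+C\sum_i\bigl\langle\lambda^{-1}|\xi_i-x_i|+\lambda^{-2}|\xi_i-x_i|^2\bigr\rangle .
$$
\end{lem}

{\bf Proof.} Use $\Psi_\delta$ as a trial state for $\G_N((1+\delta)\lambda)$. With $W=W_{N,\lambda}$, its energy in the dilated trap potential is
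$$
\sum_i\Bigl\langle W\Bigl(x_i+\frac\delta{1+\delta}(\xi_i-x_i)\Bigr)\Bigr\rangle .
$$
Expand in $\delta$, using $|\nabla W|\le C/\lambda$ and $|\nabla^2W|\le C/\lambda^2$. When the bounds for $\delta$ and $-\delta$ are added, all linear terms cancel. \hfill$\Box$

\begin{thm}\label{pressthm}
Let $d\ge2$. For bosons and for fermions, $e$ is differentiable on $(0,\cp)$ and $e'$ is locally Lipschitz. For every $\rho_1\in(0,\cp)$ there is $C$, depending only on $d,v,\gamma,\rho_1$, such that
$$
0\le P'(\rho)\le C\quad\text{for almost all }\rho\in(0,\rho_1).
$$
If $v=0$, then also $\rho P'(\rho)\le CP(\rho)$ for almost all $\rho\in(0,\rho_1)$.
\end{thm}

{\bf Proof.} Choose $\mu$ as above, and apply Lemma \ref{second} to the lift $\xi^0$ of $u(x)=x$. The minimizer $n$ is $\mu$-stable and $E_n\le\G_N$. So Lemma \ref{liftlem} and (\ref{Tbound}) give
$$
\lambda^2\,\overline D^2\G_N(\lambda)\le C(T+\|v\|n)\le C\bigl(|\G_N(\lambda)|+\|v\|N\bigr),\qquad\lambda>\rho_1^{-1/d}.
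$$
Apply Schwarz's lemma on short intervals and pass to the limit (\ref{Glimit}). Since $\G$ is continuous, we obtain $\lambda^2\G''\le C(|\G|+\|v\|)$. By (\ref{GP}),
$$
0\le P'\le C\Bigl(\frac{|e|+P}\rho+\|v\|\Bigr)
$$
in the sense of distributions on $(0,\rho_1)$. By convexity, $-C\|v\|\le e/\rho\le e'\le\mu$ there, so the right-hand side is bounded. Hence $P$ is Lipschitz, and $e'=(P+e)/\rho$ is locally Lipschitz.

If $v=0$, dilating a trial function gives $E^D(N,sL)\le s^{-2}E^D(N,L)$ for $s\ge1$. So $\lambda^2\G$ is non-increasing, which by (\ref{GP}) means $e\le dP/2$. As $e\ge0$, the last assertion follows. \hfill$\Box$

\begin{thm}\label{soundthm}
Let $d=3$ and $v=0$, and let the particles be bosons. For every $\varepsilon>0$ there is $\rho_\varepsilon>0$ such that $e''(\rho)\le8\pi+\varepsilon$ for almost all $\rho\in(0,\rho_\varepsilon)$. Moreover,
$$
\lim_{\rho\to0}\frac1\rho\int_0^\rho|e''(s)-8\pi|\,ds=0 .
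$$
\end{thm}

{\bf Proof.} By (\ref{dyson}) and convexity, $e'=(8\pi+o(1))\rho$ and $P=(4\pi+o(1))\rho^2$. We can therefore take $\mu=1$ for small densities. We claim that there is $\lambda_\varepsilon$ such that on each compact interval $I\subset(\lambda_\varepsilon,\infty)$, for all large $N$,
\begin{equation}\label{claim}
\lambda^2\,\overline D^2\G_N(\lambda)\le(48\pi+\varepsilon)\rho N,\qquad\rho=\lambda^{-3}.
\end{equation}

Suppose not. Then there are compact intervals $I_j$ moving to infinity such that, for each $j$, (\ref{claim}) fails at a point of $I_j$ for arbitrarily large $N$. Choose such an $N=N_j\ge j$ so large that, for all $\lambda\in I_j$, we have $\G_N\le(\G+\rho/j)N$ and the layer $\Lambda_{L+2\lambda}\setminus\Lambda_L$ can contain at most $N/j$ particles. At the points where (\ref{claim}) fails, the minimizing ground states satisfy
$$
T+\sum_i\langle W(x_i)\rangle+(N-n)=\G_N\le(4\pi+o(1))\rho N .
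$$
Since $W\ge1$ outside $\Lambda_{L+2\lambda}$, they form a dilute sequence. For $u(x)=x$ we have $\kappa'=0$ and $q(\nabla u)=6$. Lemmas \ref{second} and \ref{sharp} and (\ref{displR}) give
$$
\lambda^2\,\overline D^2\G_N\le12T+(CR^{-1/2}+o(1))\rho N+C_R\lambda^{-1}T .
$$
For large $R$ this implies (\ref{claim}) for large $j$, a contradiction.

Schwarz's lemma, (\ref{Glimit}) and (\ref{GP}) now give
$$
9\rho e''\le(48\pi+\varepsilon)\rho+6P/\rho=(72\pi+\varepsilon+o(1))\rho ,
$$
which proves the first assertion. The second follows from the first and from $\int_0^\rho e''=e'(\rho)=(8\pi+o(1))\rho$. \hfill$\Box$

\section{Appendix}

{\bf Proof of Lemma \ref{container}.} Consider configurations contained in $\Lambda_{L-2}$. For them $W=0$, and the hard core condition is the same on the torus as in $\R^d$. Periodizing $v$ changes their energy by at most
$$
C\sum_i\bigl(1+\dist(x_i,\partial\Lambda_L)\bigr)^{-\gamma}=o(L^d),
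$$
uniformly in the configuration. Hence $\G_N\le E_N\le E^D(N,L-2)+o(L^d)$, and (\ref{TL}) gives the upper bound.

For the lower bound let $m\le N$ and let $\Phi\in{\mathcal D}_m$ be normalized. Use (\ref{ims}) with $\eta_0=1$ on $\Lambda_{L-4}$, $\eta_0=0$ outside $\Lambda_{L-2}$, and $|\nabla\eta_0|+|\nabla\eta_1|\le C$. Because of the hard core, the localization error is $O(L^{d-1})$. In $\Phi_I$, the particles not in $I$ contribute at least $E^D(m-|I|,L-2)-o(L^d)$. The particles in $I$ lie outside $\Lambda_{L-4}$, and only $O(L^{d-1})$ of them can lie where $W<\mu+C\|v\|$. They therefore contribute at least $\mu|I|-O(L^{d-1})$. Thus
$$
\G_N\ge\min_{0\le m'\le N}\bigl(E^D(m',L-2)+\mu(N-m')\bigr)-o(L^d).
$$
By (\ref{TL}) and convexity,
$$
\liminf L^{-d}\G_N\ge\min_{0\le\rho'\le\rho}\bigl(e(\rho')+\mu(\rho-\rho')\bigr)=e(\rho).
$$

Finally, choose $\mu'$ with $\max\{0,e'(\rho+)\}<\mu'<\mu$, and let $\widetilde\G_N$ be (\ref{Gdef}) with $\mu'$ in place of $\mu$. A minimizer $n$ for $\mu$ satisfies $(\mu-\mu')(N-n)\le\G_N-\widetilde\G_N=o(L^d)$. \hfill$\Box$

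\end{document}
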